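# Swap chains for edge colorings with $(1+o(1))\Delta$ colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edges of a simple graph of maximum degree $\Delta$ can be properly colored with $\Delta+1$ colors, but known methods for generating a random edge coloring of a general graph need about $2\Delta$. With fewer colors, the chain that recolors one edge at a time can freeze. This paper shows that occasional swap moves remove the factor of two. There is an absolute constant $C$ such that the chain with swaps mixes in polynomial time on every simple graph whenever the number of colors satisfies $q\ge\Delta+C\Delta^{5/6}$. For $q\ge(1+\varepsilon)\Delta$ and large $\Delta$, its relaxation time is linear in the number of edges, which is the optimal order. It follows that edge colorings can be approximately counted, and perfectly sampled, with asymptotically as few colors as are needed for one to exist.

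## 1. Introduction

Random colorings are a standard test of Markov chain Monte Carlo methods. In a proper edge coloring, each edge of a graph receives one of $q$ colors, and edges that meet receive different colors. For a simple graph of maximum degree $\Delta$, at least $\Delta$ colors are needed, and Vizing [17] showed that $\Delta+1$ suffice. The problem considered here is how many colors are needed to draw such a coloring uniformly, or to estimate the number of them, in polynomial time.

An edge coloring is a vertex coloring of the line graph, whose degree can be $2\Delta-2$. General results on vertex colorings, such as [11, 16, 20], therefore all require more than $2\Delta-2$ colors. Abdolazimi, Liu and Oveis Gharan [1] used the structure of line graphs to reach $(10/3+\varepsilon)\Delta$. Wang, Zhang and Zhang [19] reached $(2+o(1))\Delta$. (The $\Delta$ in their title is the degree of the line graph.) Much better bounds are known for trees [3, 6].

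The obstacle at $2\Delta$ is real. Take as vertices the $(\Delta-1)$-subsets of $\{1,\dots,2\Delta-1\}$, join disjoint subsets, and color each edge with the element that lies in neither end. Then no single edge can change color. No polynomial-time method for general graphs seems to have been known below $2\Delta$ colors.

For spatial point processes, Huber [10], building on a move of Dyer and Greenhill [7], improved birth–death chains by letting a new point evict its blocker when there is exactly one. His running time bound comes from making this swap with a suitably chosen probability. The idea fits edge colorings well, since a color missing at one end of an edge is never blocked by more than one other edge. It is shown here that a chain with such swaps mixes rapidly on every simple graph once
$$q\ge\Delta+C\Delta^{5/6}.$$
No condition is placed on the girth or on the number of vertices.

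Section 2 builds the chain and shows how two moves can free a color at any edge. Section 3 recalls the Bochner method and separates the good terms from the bad ones. Section 4 states and proves the main theorem by showing that the good terms dominate.

## 2. Edge colorings

Let $G$ be a simple graph with $m\ge1$ edges and degrees at most $\Delta$. The colors are $1,\dots,q$, where $q=\Delta+s$. Assume throughout that
$$s\ge100,\qquad s^2\ge4q. \tag{1}$$
Both inequalities will follow from the hypothesis of the main theorem.

Let $\Omega$ be the set of proper edge colorings and $\pi$ the uniform distribution on $\Omega$. For a coloring $\sigma$, let $M_v=M_v(\sigma)$ be the set of colors missing at the vertex $v$, so that $|M_v|\ge s$. The colors *free* at an edge $e=uv$ are those in $L_e=M_u\cap M_v$. This set can be empty.

### 2.1. The swap chain

Suppose $e=uv$ has color $a$ and is offered a color $b\in M_v$. If $b$ is not free, then exactly one edge at $u$ blocks it. The swap gives $b$ to $e$ and offers $a$ to the blocking edge. That offer is in turn blocked by at most one edge, and so on. The net effect is to exchange $a$ and $b$ along a path. These exchanges are the classical Kempe changes, which were also used in the chains of [16, 18].

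Formally, the edges having one of two given colors form vertex-disjoint paths and cycles. A *move* at $\sigma$ is a pair of colors together with one of these paths $P$, with $|P|\ge1$ edges. The move is also denoted by $P$. Exchanging the two colors on $P$ gives a coloring $\sigma^P\in\Omega$, and the same move leads back from $\sigma^P$ to $\sigma$. Call the move a *recoloring* if $|P|=1$ and a *swap* if $|P|\ge2$.

Fix a swap probability $p\in(0,1]$. At each step the chain holds with probability $1/2$, and otherwise does the following.

- Choose uniformly an edge $e$, an endpoint $v$ of $e$, and a color $b$. If $b\notin M_v$, do nothing.
- Otherwise let $P$ be the path with colors $\sigma(e),b$ that starts at $v$. Make the move $P$ with probability $r_P$, where $r_P=1$ for a recoloring and $r_P=p$ for a swap.

Each move is proposed once from each of its ends. Writing $\nabla_PF(\sigma)=F(\sigma^P)-F(\sigma)$, the transition matrix is
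$$\mathbf K=I+\frac{\mathcal L}{2mq},\qquad \mathcal LF(\sigma)=\sum_P r_P\nabla_PF(\sigma). \tag{2}$$
It is symmetric with nonnegative eigenvalues, and so $\pi$ is stationary.

### 2.2. Freeing a color

The next construction is a short case of Vizing's fan argument. Fix an order for the two endpoints of every edge. Let $f=uv$, and let $\sigma$ be a proper coloring of either $G$ or $G-f$.

Take a triple of colors $(c,c',d)$, not necessarily distinct, none of which is the color of $f$, with
$$d\in M_v,\qquad c\in M_u,\qquad c'\in M_w.$$
Here $w$ is the neighbor joined to $u$ by color $d$, and $w=u$ if there is no such neighbor.

*Case 1:* $d\in M_u$. Make no move.

*Case 2:* $d\notin M_u$ and $c\in M_w$. Recolor $uw$ with $c$.

*Case 3:* $d\notin M_u$ and $c\notin M_w$. Then $w$ is an end of a path $Q$ with colors $c,c'$. Discard the triple if the other end of $Q$ is $u$. Otherwise $Q$ avoids $u$, because $c\in M_u$. Make the move $Q$, and then recolor $uw$ with $c$.

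A triple that is not discarded is a *route* for $f$, with *target* $d$. When present, $Q$ is its *opening move* and the recoloring of $uw$ is its *closing move*. Write $R\sigma$ for the result of following the route $R$.

In Cases 2 and 3 the color $d$ differs from $c$ and $c'$. Hence in all cases $d$ is free at $f$ in $R\sigma$. A route depends on, and changes, only the color classes of its own three colors.

**Lemma 2.1.** *Fix an edge $f$.*

*(a) Let $X$ be a set of colors containing the color of $f$, if it has one. If every vertex misses at least $s-5$ colors outside $X$, then at least $s^3/2$ routes for $f$ use no color of $X$. In particular, this holds when $|X|\le5$.*

*(b) At any stage of a route, the starting coloring is determined by the current coloring, the triple, and which of the two moves have been made. So for given $\tau$ and $d$, at most $3q^2$ pairs $(\sigma,R)$ have target $d$ and $R\sigma=\tau$.*

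*(c) A given move at a given coloring is the opening move for at most $2$ triples, and the closing move for at most $q$ triples.*

**Proof.** (a) There are at least $s-5$ choices of $c$, and for each of them at least $(s-5)^2$ choices of $(d,c')$. For fixed $c,c'$, the path with these colors from $u$ has at most one other end $w$. As $G$ is simple, at most one value of $d$ is discarded. The number of routes is thus at least $(s-5)((s-5)^2-q)$, which is at least $s^3/2$ by (1).

(b) If any move has been made, then $w$ is joined to $u$ by color $d$ before the closing move, and by color $c$ after it. Once $w$ is known, the moves can be undone.

(c) For an opening move, $w$ is one of the two ends of the path. This choice determines $c$ and $c'$, and $d$ is the color of $uw$. A closing move determines $c$ and $d$. ∎

Routes also give irreducibility, by the class-by-class argument used for Kempe equivalence in [15].

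**Lemma 2.2.** *The swap chain is irreducible.*

**Proof.** By Vizing's theorem some $\tau\in\Omega$ uses only the colors $1,\dots,\Delta+1$. Suppose the current coloring has the same color classes $1,\dots,i-1$ as $\tau$, where $i\le\Delta+1$. Each vertex meets at most $\Delta+2-i$ edges outside those classes. It therefore misses at least $s-2$ colors outside $X=\{1,\dots,i\}$.

For each edge of color $i$ in turn, follow a route avoiding $X$ and recolor the edge with the target. This empties class $i$. Now recolor the edges of the matching $\tau^{-1}(i)$ with $i$, one at a time. By induction on $i$, the chain can reach $\tau$ from any state. ∎

## 3. Spectral gaps by the Bochner method

Give $\Omega$ the counting measure, and for $F:\Omega\to\mathbf R$ let
$$\mathcal E(F)=-\langle F,\mathcal LF\rangle=\frac12\sum_{\sigma,P}r_P(\nabla_PF(\sigma))^2.$$
Suppose that
$$\|\mathcal LF\|^2\ge\gamma\,\mathcal E(F)\qquad\text{for all }F. \tag{3}$$
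Taking $F$ to be an eigenfunction shows that every nonzero eigenvalue of $-\mathcal L$ is at least $\gamma$.

The Bochner method proves (3) by expanding the left side over pairs of moves. It was developed for particle systems in [2], and has recently been applied to the hard-core model [8] and to colorings [5]. The completion of squares at a vertex in (5) below also underlies the treatment of line graphs in [4, 19].

### 3.1. Pairs of moves

Say that two moves $P,Q$ at $\sigma$ *commute* if they share no color or share no vertex. Each is then still a move after the other is made, and they can be made in either order. Put
$$\nabla_P\nabla_QF(\sigma)=F((\sigma^P)^Q)-F(\sigma^P)-F(\sigma^Q)+F(\sigma).$$
All other pairs, including $P=Q$, are said to *conflict*. For $c\in L_e$, let $g_{e,c}(\sigma)$ be the change in $F$ when $e$ is recolored with $c$.

The following sums of first differences will be used:
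$$D=\sum_{\sigma,e}\sum_{c\in L_e}g_{e,c}^2,\qquad W=\sum_{\sigma,e}(|L_e|+1)\sum_{c\in L_e}g_{e,c}^2,\qquad N_j=\sum_{\sigma,P}|P|^j(\nabla_PF)^2 .$$
The sum $N_j$ runs over all moves, and $j\in\{-1,0,1\}$.

For $i\in\{0,1,2\}$, let $S_i$ be the sum of $(\nabla_P\nabla_QF(\sigma))^2$ over all $\sigma$ and all ordered commuting pairs that contain at most $i$ swaps. The good terms are collected in
$$A=W+\sum_\sigma\ \sum_{P,Q\text{ commuting}}r_Pr_Q(\nabla_P\nabla_QF)^2.$$
Thus $W\le A$ and $S_i\le A/p^i$.

**Lemma 3.1.** *For every $F$,*
$$\|\mathcal LF\|^2\ge\tfrac14A-\tfrac52D-8qp^2N_1. \tag{4}$$

**Proof.** Write $\|\mathcal LF\|^2=\sum_{\sigma,P,Q}r_Pr_Q\nabla_PF\,\nabla_QF$ and divide the ordered pairs into four kinds.

*Commuting pairs.* The sum of $\nabla_PF\,\nabla_QF$ over the four colorings $\sigma,\sigma^P,\sigma^Q,(\sigma^P)^Q$ equals $(\nabla_P\nabla_QF)^2$. These pairs therefore contribute $(A-W)/4$.

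*Two conflicting recolorings.* Either they act on the same edge, or they give the same new color to two adjacent edges. Let
$$J_e=\sum_{c\in L_e}g_{e,c},\qquad J_{v,c}=\sum_{e\ni v:\ c\in L_e}g_{e,c}.$$
Since $G$ is simple, these pairs contribute
$$\sum_{\sigma,e}J_e^2+\sum_{\sigma,v,c}J_{v,c}^2-2D. \tag{5}$$
For any $k$ numbers, $\sum_a(\sum_b(x_b-x_a))^2=\frac k2\sum_{a,b}(x_b-x_a)^2$. Apply this to the values of $F$ on the $|L_e|+1$ colorings that agree off $e$. The result is $\sum_{\sigma,e}J_e^2=W/2$.

*A swap and a conflicting recoloring.* Let the swap $P$ have ends $x,y$, and let $c_x,c_y$ be the colors of $P$ missing there. A recoloring conflicts with $P$ exactly when it acts on an edge of $P$, gives $c_x$ to an edge at $x$, or gives $c_y$ to an edge at $y$. The sum of $g_{e,c}$ over these recolorings is
$$\sum_{e\in P}J_e+J_{x,c_x}+J_{y,c_y}-g_P^*.$$
Here $g_P^*=g_{xy,c_x}$ if $xy$ is an edge and $c_x=c_y$, and $g_P^*=0$ otherwise.

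At a fixed $\sigma$, each $J_e$, $J_{v,c}$ and $g_{e,c}$ occurs in this expression for at most $q$ swaps, since only the second color of the swap remains to be chosen. Use $2p|zz'|\le z^2/(2q)+2qp^2z'^2$ on each product. Counting both orders, these pairs contribute at least
$$-\frac12\Big(\sum_{\sigma,e}J_e^2+\sum_{\sigma,v,c}J_{v,c}^2+D\Big)-2qp^2\sum_{\sigma}\sum_{|P|\ge2}(|P|+3)(\nabla_PF)^2.$$

*Two conflicting swaps.* A move that conflicts with $P$ is determined by a shared vertex, a shared color and one more color. There are at most $2q(|P|+1)$ of them. By $zz'\ge-(z^2+z'^2)/2$, these pairs contribute at least
$$-2qp^2\sum_{\sigma}\sum_{|P|\ge2}(|P|+1)(\nabla_PF)^2.$$

Adding the four contributions, and using $4|P|+8\le8|P|$ for swaps, gives (4). ∎

If $q\ge2\Delta+9$, then $W\ge11D$ and the good terms win without any swaps. For smaller $q$, the differences of $F$ might be concentrated on edges with few free colors. The next section uses the second differences in $A$ to handle this.

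## 4. Bounding the mixing time

The cost of following a route is measured by
$$\Lambda=(q/s)^3\ge1,$$
which compares the number of all triples with the number of routes guaranteed by Lemma 2.1.

**Theorem 4.1.** *There is an absolute rational constant $\alpha\in(0,1)$ with the following property. Let $G$ be a simple graph with $m\ge1$ edges and degrees at most $\Delta$, and let $q=\Delta+s$ with $s\ge1$. Suppose that $\Lambda^2\le\alpha q$. Then the swap chain with $p=\alpha\Lambda^{-3}$ is irreducible and has spectral gap at least $p/(2m)$. Consequently, for all $\sigma,\tau\in\Omega$ and $t\ge0$,*
$$\left|\frac{\mathbf K^t(\sigma,\tau)}{\pi(\tau)}-1\right|\le q^m\exp\Big(-\frac{pt}{2m}\Big). \tag{6}$$
*The hypothesis holds whenever $q\ge\Delta+C\Delta^{5/6}$, where $C=32/\alpha$.*

For fixed $\varepsilon\in(0,1]$, $q\ge(1+\varepsilon)\Delta$ and large $\Delta$, the relaxation time is $O(m/\varepsilon^9)$ and the mixing time is $O(m^2\log q/\varepsilon^9)$. The first bound has the right order in $m$. Each edge lies in at most $q-1$ moves, so the test function $\mathbf 1(\sigma(e)=1)$ shows that the gap is at most $1/(2m)$.

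The theorem gives algorithms for the problems raised in the introduction.

**Corollary 4.2.** *For simple graphs and $q\ge\Delta+C\Delta^{5/6}$, there is a fully polynomial randomized approximation scheme for the number of proper edge colorings. An exactly uniform coloring can be generated in expected time polynomial in $m$ and $q$.*

**Proof.** A starting state can be found in polynomial time [14], and (6) gives almost uniform samples on $G$ and on all its subgraphs.

Let $Z(G)$ be the number of colorings. The ratio $Z(G)/(qZ(G-f))$ is the mean of $|L_f|/q\in[0,1]$ over colorings of $G-f$. A route for $f$, followed by giving $f$ the target color, extends a coloring of $G-f$ to one of $G$. Lemma 2.1(a) and (b) then give
$$Z(G-f)\,s^3/2\le3q^2Z(G).$$
So the mean is at least $1/(6\Lambda)$, and it can be estimated to small relative error from polynomially many samples. Deleting edges one at a time and multiplying the estimates, as in [13], gives the approximation scheme.

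For exact sampling, use the standard device of a rare brute force correction (see [9]). Choose $t$ so that the right side of (6) is at most $\eta=q^{-3m}$, and let $\nu$ be the law of the chain after $t$ steps. Then $\pi=(\nu+\eta\nu')/(1+\eta)$ for some probability distribution $\nu'$. With probability $1/(1+\eta)$, run the chain. Otherwise compute $\nu'$ exactly and draw from it. The second branch costs $q^{3m}$ times a polynomial, so the expected time is polynomial. ∎

**Proof of Theorem 4.1.** First suppose $s\ge C\Delta^{5/6}$. Then $s^6\ge C\max(\Delta,s)^5\ge Cq^5/32$, which says that $\Lambda^2\le\alpha q$. This proves the last assertion.

The hypothesis gives $q\ge1/\alpha$ and $s\ge q^{5/6}$, so (1) holds when $\alpha$ is small. It also gives $p\ge q^{-2}$. Below, $\lesssim$ and $O(\cdot)$ hide absolute constants that do not depend on $\alpha$. The aim is to bound both bad terms in (4) by a small multiple of $A$.

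Let $P$ be a move at $\sigma$, let $f\in P$, and let $R$ be a route for $f$ that avoids the two colors of $P$. Every move of $R$ commutes with $P$. Hence $\nabla_PF(R\sigma)-\nabla_PF(\sigma)$ is a sum of at most two second differences. Squaring and averaging over these routes gives
$$(\nabla_PF(\sigma))^2\le\frac6{s^3}\sum_R\Big[(\nabla_PF(R\sigma))^2+\sum_{Q\text{ a move of }R}(\nabla_P\nabla_QF)^2\Big], \tag{7}$$
where each second difference is evaluated at the coloring at which $Q$ is made.

*Recolorings.* Sum (7) over all $\sigma$ and all recolorings $P$. The target of $R$ is free at $f$ in $\tau=R\sigma$. So by Lemma 2.1(b), the term $(\nabla_PF(\tau))^2$ occurs at most $3q^2|L_f(\tau)|$ times.

By Lemma 2.1(b) and (c), a given second difference occurs $O(1)$ times with $Q$ an opening move, and $O(q)$ times with $Q$ a closing move. Closing moves are recolorings. Since $p\ge q^{-2}$,
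$$D\lesssim s^{-3}\big(q^2W+S_1+qS_0\big)\lesssim\frac\Lambda q\,A. \tag{8}$$

*Long swaps.* Now sum (7) over all $\sigma$, all moves $P$ and all $f\in P$. Fix a second difference $\nabla_P\nabla_QF$ at a given coloring.

- If $Q$ is an opening move, then $f$ is an edge of $P$ at a neighbor of an end of $Q$. There are $O(\Delta)$ such edges, with $O(1)$ triples for each.
- If $Q$ is a closing move, then $f$ is an edge of $P$ that meets $Q$. There are $O(1)$ such edges, with $O(q)$ triples for each.

Therefore
$$N_1\lesssim s^{-3}(q^2H+qS_2),\qquad H=\sum_{\tau,P,f,d}(\nabla_PF(\tau))^2,$$
where $f\in P$, and $d$ ranges over the colors in $L_f(\tau)$ other than those of $P$.

For each tuple $(\tau,P,f,d)$, the coloring $\tau^P$ can be reached in at most four moves. First recolor $f$ with $d$. Then make the moves given by the nonempty pieces of $P-f$. Finally give $f$ its color in $\tau^P$.

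A given move at a given coloring arises in this way from $O(q)$ tuples. The first or last move reveals $f$, $d$ and one color of $P$, which leaves the other color to be chosen. A middle move reveals both colors of $P$, and then $f$ is one of at most $2\Delta$ edges at the ends of the piece and $d$ is its current color. In either case the tuple is then known up to $O(1)$ choices. By the Cauchy–Schwarz inequality, $H\lesssim qN_0$.

Thus $N_1\le C_1\Lambda N_0+C_1\Lambda q^{-2}S_2$ for an absolute constant $C_1$. Since
$$C_1\Lambda\le\frac{|P|}2+\frac{C_1^2\Lambda^2}{2|P|},$$
it follows that
$$N_1\lesssim\Lambda^2N_{-1}+\Lambda q^{-2}S_2. \tag{9}$$

*Carrying out a swap one edge at a time.* It remains to bound $N_{-1}$, to which the recolorings contribute $D$. Fix a swap $P$ at $\sigma$, with colors $a,b$ and edges $f_1,\dots,f_\ell$ in order.

Choose random routes $R_1,\dots,R_\ell$ for these edges, all at the coloring $\sigma$. The route $R_i$ is uniform among those for $f_i$ that avoid $a$, $b$ and, when $i>1$, the colors of $R_{i-1}$. By Lemma 2.1(a), any value of one route has probability at most $2s^{-3}$. Any value of two consecutive routes has probability at most $4s^{-6}$. Let $d_i$ be the target of $R_i$, and let $\sigma_i=R_i\sigma$.

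Let $\tau$ be a coloring that has the same $a$ and $b$ classes as $\sigma$, and in which $d_i$ is free at $f_i$. Define $T_i\tau$ by recoloring $f_i$ with $d_i$ and then exchanging $a,b$ on $f_1,\dots,f_{i-1}$. This takes at most two moves. Put
$$\phi_i(\tau)=F(T_i\tau)-F(\tau).$$

When $|i-k|=1$, the routes $R_i$ and $R_k$ have disjoint colors. So $\sigma_{ik}=R_kR_i\sigma$ is well defined and equals $\sigma_{ki}$. Let $\tau_{ik}$ be $T_i\sigma_{ik}$ with $f_k$ recolored $d_k$. In this coloring $f_i$ and $f_k$ carry their targets, and the edges of $P$ preceding both have been exchanged. Hence $\tau_{ik}=\tau_{ki}$. Set
$$\theta_{ik}=\big[F(\tau_{ik})-F(T_i\sigma_{ik})\big]+\big[\phi_i(\sigma_{ik})-\phi_i(\sigma_i)\big].$$
The first bracket is the difference along one recoloring. The moves of $T_i$ use only the colors $a,b,d_i$, so they commute with those of $R_k$. The second bracket is therefore a sum of at most four second differences, each pairing a move of $T_i$ with a move of $R_k$.

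Since $\theta_{ik}=F(\tau_{ik})-F(\sigma_{ik})-\phi_i(\sigma_i)$, the symmetry in $i$ and $k$ gives
$$\phi_{i+1}(\sigma_{i+1})-\phi_i(\sigma_i)=\theta_{i,i+1}-\theta_{i+1,i}.$$
Summing over $i$,
$$\begin{aligned}\nabla_PF(\sigma)={}&\big[\nabla_PF(\sigma)-\nabla_PF(\sigma_\ell)\big]+\big[\nabla_PF(\sigma_\ell)-\phi_\ell(\sigma_\ell)\big]\\&+\phi_1(\sigma_1)+\sum_{i=1}^{\ell-1}(\theta_{i,i+1}-\theta_{i+1,i}).\end{aligned} \tag{10}$$
Up to sign, the first bracket consists of at most two second differences. The second bracket is the difference along a recoloring of $f_\ell$, and $\phi_1(\sigma_1)$ is the difference along a recoloring of $f_1$.

In all, (10) has at most $10\ell$ terms. So $(\nabla_PF(\sigma))^2/|P|$ is at most $10$ times the sum of their squares. Take expectations over the routes and sum over $(\sigma,P)$.

Each term depends only on $\sigma$, $P$, a position on $P$, and one or two routes. The table gives the number of such data that can produce a given difference at a given coloring, and the resulting contribution to $N_{-1}$ up to a constant.

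| Type | Term | Number of data | Probability at most | Contribution |
|---|---|---|---|---|
| 1 | $P$ with the opening move of $R_\ell$ | $O(1)$ | $2s^{-3}$ | $\Lambda q^{-3}S_2$ |
| 2 | $P$ with the closing move of $R_\ell$ | $O(q)$ | $2s^{-3}$ | $\Lambda q^{-2}S_1$ |
| 3 | End recoloring of $f_1$ or $f_\ell$ | $O(q^3)$ | $2s^{-3}$ | $\Lambda D$ |
| 4 | Recoloring of $f_k$ in $\theta_{ik}$ | $O(q^6)$ | $4s^{-6}$ | $\Lambda^2D$ |
| 5 | Move of $T_i$ with the opening move of $R_k$ | $O(q^3)$ | $4s^{-6}$ | $\Lambda^2q^{-3}S_2$ |
| 6 | Move of $T_i$ with the closing move of $R_k$ | $O(q^4)$ | $4s^{-6}$ | $\Lambda^2q^{-2}S_1$ |

To check the counts, first fix the direction of $P$, the sign of $k-i$, which of $a,b$ was the color of $f_i$, and which moves have already been made. These are $O(1)$ choices. The data can then be recovered from the current coloring, the edge $f_i$, the colors $a,b$ and the triples. Indeed, undo the moves of $T_i$, find $P$ as the component with colors $a,b$ through $f_i$, and undo the routes by Lemma 2.1(b). The remaining choices are as follows.

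- **Types 1 and 2.** The path $P$, and hence $f_\ell$, is known. Lemma 2.1(c) bounds the number of triples.
- **Type 3.** The recoloring reveals the edge, its target and one of $a,b$. Three colors remain to be chosen.
- **Type 4.** The recoloring reveals $f_k$, $d_k$ and one of $a,b$. There are at most $2\Delta$ choices for the adjacent edge $f_i$, whose current color is $d_i$. Five colors remain.
- **Types 5 and 6.** If the move of $T_i$ is the recoloring of $f_i$, it reveals $f_i$, $d_i$ and one of $a,b$. Otherwise it reveals $a,b$, and $f_i$ is one of at most $2\Delta$ edges at its ends, with current color $d_i$. Either way, $O(q)$ choices determine $f_i,d_i,a,b$, and hence $f_k$. The other two colors of $R_i$ give a factor $q^2$. Lemma 2.1(c) bounds the number of triples for $R_k$.

Adding the rows of the table,
$$N_{-1}\lesssim\Lambda^2\big(D+q^{-2}S_1+q^{-3}S_2\big). \tag{11}$$

*Balancing the terms.* Combine (8), (9) and (11) with $S_i\le A/p^i$. Since $p=\alpha\Lambda^{-3}$ and $\Lambda^2\le\alpha q$,
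$$qp^2N_1\lesssim\Big(p^2\Lambda^5+\frac{p\Lambda^4}{q}+\frac{\Lambda^4}{q^2}+\frac\Lambda q\Big)A\lesssim\alpha A.$$
By (8), also $D\lesssim\alpha A$ and $pqD\lesssim\alpha A$.

For a small enough absolute $\alpha$, Lemma 3.1 now gives $\|\mathcal LF\|^2\ge A/8$, while
$$pq\,\mathcal E(F)\le\tfrac12\big(pqD+qp^2N_1\big)\le A/8.$$
So (3) holds with $\gamma=pq$. By Lemma 2.2 and (2), the spectral gap of $\mathbf K$ is at least $p/(2m)$. Finally, $\mathbf K$ is symmetric with nonnegative eigenvalues and $|\Omega|\le q^m$, which gives (6). ∎

Moving a defect along an alternating path, as in (10), goes back to the work of Jerrum and Sinclair on matchings [12]. Here the defect needs a free color at every position, and freeing one may itself take a long swap. The argument closes because those auxiliary swaps enter (7) and (10) only through second differences, which the Bochner expansion supplies with a positive sign.

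## 5. Conclusions

With fewer than $2\Delta$ colors an edge may have no free color, and single edge recoloring can stop altogether. Swaps provide many ways to free a color from every state. Making them with a small probability keeps this benefit while limiting their conflicts with other moves. The result is polynomial-time sampling and approximate counting with $\Delta+O(\Delta^{5/6})$ colors on all simple graphs.

The leading term $\Delta$ cannot be improved. The exponent $5/6$ comes from the counting in the proof, and no attempt was made to optimize the constant $C$. The range between $\Delta+1$ and $\Delta+C\Delta^{5/6}$ colors is not settled here.
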